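\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\LL}{\mathcal L}
\newcommand{\La}{\Lambda}
\newcommand{\Ga}{\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\Sp}{\operatorname{Sp}}

\title{Hall rays for approximation by algebraic numbers\\
and on nondegenerate curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Given $n\ge2$, we study the best constant $\liminf H(\alpha)^{n+1}|\xi-\alpha|$ in the approximation of a real number $\xi$ by algebraic numbers $\alpha$ of degree at most $n$. We prove that it takes every positive value on a set of Hausdorff dimension $1$, and every small value in every interval. We also prove an analog of Hall's theorem on every analytic nondegenerate curve in $\RR^n$, for simultaneous approximation and for linear forms, with any norm.
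\end{abstract}

\section{Introduction}

Let $n\ge2$ be an integer. Let $H(P)$ be the largest absolute value of the coefficients of a polynomial $P$, and let $H(\alpha)$ be the corresponding height of the minimal polynomial over $\ZZ$ of an algebraic number $\alpha$. The {\it approximation constants} in degree $n$ of a transcendental real number $\xi$ are
$$
c_n(\xi)=\liminf_{H(\alpha)\to+\infty}H(\alpha)^{n+1}|\xi-\alpha|\;,\qquad
c'_n(\xi)=\liminf_{H(P)\to+\infty}H(P)^{n}|P(\xi)|\;,
$$
where $\alpha$ ranges over the real algebraic numbers, and $P$ over the integer polynomials, of degree at most $n$. The {\it Lagrange spectra} $\Sp_n$ and $\Sp'_n$ are the sets of their finite values.

In degree one, Hall \cite{Hal} proved that the values of $\liminf q^2|\xi-p/q|$ fill an interval with endpoint $0$, called a {\it Hall ray}. Our first result extends this to all degrees.

\begin{theo}[Hall-type theorem for algebraic numbers]\label{th:alg}
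Let $n\ge2$.
\begin{enumerate}
\item[(1)] There exist $c_0,\nu>0$ such that, for every $c\in\;]0,c_0]$, the set $\{\xi:c_n(\xi)=c\}$ meets every nontrivial interval in a set of Hausdorff dimension at least $1-c^\nu$.
\item[(2)] For every $c>0$, this set has Hausdorff dimension $1$. In particular, $\Sp_n=[0,+\infty[$.
\end{enumerate}
The same assertions hold for $c'_n$ and $\Sp'_n$.
\end{theo}

The main difficulty lies in (1). The large values in (2) come from the way the naive height behaves near infinity.

Davenport and Schmidt \cite{DS} proved that $c_2$ is finite. The existence of a transcendental $\xi$ with $c'_n(\xi)>0$, or with $0<c_n(\xi)<+\infty$, was asked by Bugeaud \cite[Problems 24, 25]{Bug}. It was established by Badziahin and Velani \cite{BV} for $n=2$ and by Beresnevich \cite{Ber} in general. Beresnevich, Nesharim and Yang \cite{BNY} then proved that these numbers form an absolute winning set. These results bound the constants, but do not prescribe their values.

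\medskip
Now let $\|\cdot\|$ be any norm on $\RR^n$. For $y\in\RR^n$, define
$$
c_{\rm sim}(y)=\liminf_{q\to+\infty}\;q\min_{p\in\ZZ^n}\|qy-p\|^n\;,\qquad
c_{\rm lin}(y)=\liminf_{q\in\ZZ^n,\;q\to\infty}\|q\|^n\,d(q\cdot y,\ZZ)\;.
$$
Kleinbock \cite{Kle} proved that the values of each of these functions are dense between $0$ and their supremum. A Hall ray for $c_{\rm sim}$ was found by Cheung, Wang and Zhang \cite{CWZ} when $n=2$, and by Wei and Yang \cite{WY} for all $n$ and all weights. In these works $y$ ranges over the whole of $\RR^n$. In \cite[\S1.3]{CWZ}, the problem is raised of finding a Hall ray when $y$ is confined to a nondegenerate one-dimensional subset of the plane. We solve it for analytic curves, in every dimension.

\begin{theo}[Hall-type theorem for curves]\label{th:curves}
Let $n\ge2$, and let $f$ be a real analytic map from an interval to $\RR^n$ whose image lies in no affine hyperplane. There exist $c_0,\nu>0$ such that, for every $c\in\;]0,c_0]$, each of the sets
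$$
\{x:c_{\rm sim}(f(x))=c\}\qquad\text{and}\qquad\{x:c_{\rm lin}(f(x))=c\}
$$
has Hausdorff dimension at least $1-c^\nu$.
\end{theo}

Every connected analytic submanifold of $\RR^n$ lying in no affine hyperplane contains such a curve (see \cite[\S2.1]{Ber}), so its two spectra also contain an interval $]0,c_0]$. Our constants $c_0$ are not effective, and we do not treat weighted approximation.

\medskip
Both theorems follow from Theorem \ref{th:main}. By Dani's correspondence \cite{Dan}, we have to prescribe the depth of the excursions of an orbit in the space of lattices, with only one real parameter at our disposal. Kleinbock \cite{Kle} varies this depth continuously by moving in the centralizer of the flow, but such a motion leaves the curve. We show that if some depth could not be approached, then the lattices from which it cannot be approached would fill a long arc in a particular subgroup of the centralizer (Proposition \ref{prop:drift}). We then show that the depth of a suitable excursion crosses the forbidden value along this arc (Section \ref{sec:exc}).

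Several tools come from elsewhere. Section \ref{sec:basic} uses the nondivergence theorem of Kleinbock and Margulis \cite{KM}, an auxiliary diagonal flow in the manner of \cite{BNY}, and an integral inequality of the kind introduced in \cite{EMM}. Extracting extra invariance from a minimal set is an idea of Margulis \cite{Mar}. The passage from single prescribed excursions to a prescribed lower limit follows the scheme used in negative curvature by Parkkonen and Paulin \cite{PP1,PP2}.

\section{Preliminaries}

Let $m=n+1$. We write vectors of $\RR^m$ as $v=(v_0,v')=(v_0,v_1,v'')$, and index the coordinates of $\RR^n$ by $1,\dots,n$. The standard basis of $\RR^m$ is $e_0,\dots,e_n$, and $|\cdot|$ is the supremum norm on vectors, multivectors and matrices. Let $X$ be the space of lattices of covolume $1$ in $\RR^m$. We denote by $\sys\La$ the least norm of a nonzero vector of $\La$, by $\La^*$ the dual lattice, and by $A^*$ the inverse transpose of a matrix $A$.

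For $t,\sigma\in\RR$, and for $a\in\RR^n$ with $\lambda=1+a_1>0$, let
\begin{gather*}
g_t=\diag(e^{nt},e^{-t},\dots,e^{-t})\;,\qquad
b_t=\diag(e^{(n-1)t},e^{(n-1)t},e^{-2t},\dots,e^{-2t})\;,\\
u(\sigma)v=(v_0+\sigma v_1,\,v')\;,\qquad
z(a)v=\lambda^{-2/m}(\lambda v_0,\;v'+v_1a)\;.
\end{gather*}
These maps have determinant $1$. We have $g_tu(\sigma)g_{-t}=u(e^{mt}\sigma)$ and $z(a')z(a)=z(a+\lambda a')$. Both $b_s$ and $z(a)$ commute with all $g_t$ and $u(\sigma)$.

A function $\phi$ is {\it $(C,\alpha)$-good} on an interval $V$ if, for every subinterval $J$ and every $\eps>0$, the set where $|\phi|<\eps\sup_J|\phi|$ has measure at most $C\eps^\alpha\Leb(J)$ in $J$. A maximum of such functions is $(C,\alpha)$-good. The following is \cite[Theorem 5.2]{KM}, applied to the lattice $\rho^{-1}\La$ and integrated. Here $3^mJ$ is the dilate of $J$ about its midpoint.

\begin{theo}[Kleinbock--Margulis]\label{th:KM}
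For all $C,\alpha,\kappa>0$ there exists $C'$ with the following property. Let $J$ be an interval, $A:3^mJ\to{\rm GL}_m(\RR)$ a continuous map, $\La$ a lattice and $\rho>0$. Assume that for every exterior product $\omega$ of $k\ge1$ independent vectors of $\La$, the function $|A(\cdot)\omega|$ is $(C,\alpha)$-good on $3^mJ$, with supremum at least $\kappa\rho^k$ on $J$. Then
$$
\int_J\sys(A(\sigma)\La)^{-\alpha/2}\,d\sigma\le C'\rho^{-\alpha/2}\Leb(J)\;.
$$
\end{theo}

\begin{lemm}\label{lem:good}
Let $\F$ be a finite dimensional space of real analytic functions near $x_0$. There exist an interval $V$ around $x_0$, $C>0$ and $\alpha\in\;]0,1]$ such that every $\phi\in\F$ is $(C,\alpha)$-good on $V$ and satisfies $\Leb(J)\sup_J|\phi'|\le C\sup_J|\phi|$ for every subinterval $J$ of $V$.
\end{lemm}

\begin{proof}
The first claim is \cite[Prop.~3.4]{KM}, and it also applies to the space of derivatives. By compactness of the unit sphere of that space and Rolle's theorem, the number of zeros of a nonzero $\phi'$ in $V$ is bounded if $V$ is small. Hence $\int_J|\phi'|\ll\sup_J|\phi|$. Since $\phi'$ is good, $\Leb(J)\sup_J|\phi'|\ll\int_J|\phi'|$.
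\end{proof}

\section{The approximation constants}\label{sec:frame}

\noindent{\bf The data $\D$.} {\it We fix a compact interval $I$, real analytic functions $f_0,\dots,f_n$ near $I$ whose Wronskian does not vanish, a continuous family $(N_x)_{x\in I}$ of norms on $\RR^n$, and one of three types $(D_0)$, $(D_1)$, $(S)$.}

\medskip
We write $(D)$ for either of the first two types. Let $\theta=1$ in type $(D_1)$ and $\theta=0$ otherwise. For a lattice $\La$ and a matrix $A$, put $\La^\natural=\La$, $A^\natural=A$ in type $(D)$, and $\La^\natural=\La^*$, $A^\natural=A^*$ in type $(S)$. Unless otherwise stated, the constants in $\ll$ depend only on $\D$.

Let $W(x)=\chi(x)\big(f_j^{(i)}(x)/i!\big)_{0\le i,j\le n}$, where $\chi>0$ is chosen so that $|\det W|=1$, and let $\La_x=W(x)\ZZ^m$. For $v\ne0$, define
$$
F_x(v)=|v_0|\,\frac{N_x(v')^{n+\theta}}{|v_1|^\theta}\;,\qquad
G_x(v)=\frac{|v|^{m+1}}{|v'|^{m}}\,\frac{N_x(v')^{n+\theta}}{|v_1|^\theta}\;,
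$$
with the value $+\infty$ when a denominator vanishes. Both functions are homogeneous of degree $m$, and $F_x$ is invariant under $g_t^\natural$. The map $(x,v)\mapsto G_x(v)\in\;]0,+\infty]$ is continuous, and $G_x(v)\gg|v|^m$. Moreover $G_x\ge F_x$, with equality when $|v_0|=|v'|$. Let
$$
h_x(\La)=\min_{v\in\La^\natural-\{0\}}G_x(v)\;,\qquad\delta(\La)=\sys\La^\natural\;.
$$
Then $h$ is finite and continuous on $I\times X$, and $h_x\gg\delta^m$.

Outside a countable set of $x$, the numbers $f_0(x),\dots,f_n(x)$ are linearly independent over $\QQ$. For such $x$, the {\it approximation constant} $c_\D(x)$ is the lower limit of $F_x(v)$ as $v$ tends to infinity in $\La_x^\natural$, subject to $|v_0|\le1$ in type $(D)$ and to $|v'|\le1$ in type $(S)$.

\begin{lemm}\label{lem:dani}
For such $x$, we have $c_\D(x)=\liminf_{t\to+\infty}h_x(g_t\La_x)$.
\end{lemm}

\begin{proof}
The component just constrained is the one expanded by $g_t^\natural$, and it vanishes on no nonzero vector of $\La_x^\natural$. As $v$ tends to infinity under the constraint, the time $t$ at which the two components of $g_t^\natural v$ have equal norms tends to $+\infty$. At this time $G_x(g_t^\natural v)=F_x(v)$, which gives one inequality. Conversely, if $t_k\to+\infty$ and $G_x(g_{t_k}^\natural v_k)$ is bounded, then the expanded component of $v_k$ tends to $0$. Hence $v_k\to\infty$, and we conclude using $G_x\ge F_x$.
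\end{proof}

The result we are aiming at, Theorem \ref{th:main}, is local on $I$. Until its proof is complete, we may therefore assume that $W$ is defined on $3^mI$, and that Lemma \ref{lem:good} holds on $3^mI$ for the space $\F$ spanned by the minors of $W$.

\medskip\noindent{\bf States and moves.}
A {\it state} is a triple $y=(\La,x,\eps)$ with $\La\in X$, $\eps\ge0$ and $[x-5\eps,x+5\eps]\subset I$. It is {\it flat} if $\eps=0$. We write $h(y)=h_x(\La)$, and apply functions and subsets of $X$ to states through their first entry. For $\eps>0$, let
$$
U_{x,\eps}(\sigma)=d_\eps\,W(x+\eps\sigma)W(x)^{-1}\,d_\eps^{-1}\;,\qquad d_\eps=\diag(1/\eps,1,\dots,1)\;.
$$
The first row of $W'W^{-1}$ is $(\chi'/\chi,1,0,\dots,0)$. Therefore, with $E_{01}v=v_1e_0$,
\begin{equation}\label{eq:ode}
U_{x,\eps}'=(E_{01}+\eps B)\,U_{x,\eps}\;,
\end{equation}
where $B=B(x,\eps,\sigma)$ is bounded and its first row vanishes off the diagonal. So $U$ extends continuously by $U_{x,0}=u$, and it is bounded for $|\sigma|\le5$. For $|\sigma|\le5$ and $t\ge0$, put
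$$
y(\sigma,t)=\big(g_tU_{x,\eps}(\sigma)\La,\;x+\eps\sigma,\;e^{-mt}\eps\big)\;.
$$
Then $y(\sigma,t)(\sigma',t')=y(\sigma+e^{-mt}\sigma',t+t')$. The triples of the form $(g_t\La_x,x,e^{-mt})$ are sent to triples of the same form.

The {\it window} of $(\sigma,t)$ is $[\sigma-5e^{-mt},\sigma+5e^{-mt}]$. We call $(\sigma,t)$ a {\it move} if its window lies in $]-5,5[$. Moves send states to states. The composition of two moves is a move, whose window lies in that of the first.

\section{The basic properties of bounded orbits}\label{sec:basic}

\subsection{A contraction inequality}

With $\alpha$ given by Lemma \ref{lem:good}, let $\beta=\alpha/2$, $\gamma=\beta/(2n)$ and
$$
\Phi(\La)=\int_0^{+\infty}e^{-\gamma s}\,\delta(b_s\La)^{-\beta}\,ds\;\in\;]0,+\infty]\;.
$$
Since $s\mapsto\log\delta(b_s\La)$ is Lipschitz, we have, for $s\ge0$,
\begin{equation}\label{eq:phi}
\delta(b_s\La)\gg\Phi(\La)^{-1/\beta}e^{-s/(2n)}\;,\qquad\Phi(b_s\La)\le e^{\gamma s}\Phi(\La)\;.
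\end{equation}
By Fatou's lemma and Mahler's criterion, the sets $\{\Phi\le K\}$ are compact. If $A$ is one of $g_t$, $b_t$, $u(\sigma)$, $z(a)$, with its parameter in a compact set, then $b_sA^{\pm1}b_{-s}$ is bounded for $s\ge0$. So $A$ changes $\Phi$ by a bounded factor.

\begin{prop}\label{prop:contr}
For every state $y$ and every $t\ge0$,
$$
\int_{-5}^5\Phi(y(\sigma,t))\,d\sigma\ll1+e^{-\gamma t}\,\Phi(y)\;.
$$
Furthermore, $\Phi(\La_x)$ is finite for almost every $x\in I$.
\end{prop}

\begin{proof}
Let $y=(\La,x,\eps)$ and $U=U_{x,\eps}$. We claim that for every decomposable $\omega\in\bigwedge^k\RR^m$ with $1\le k\le n$, and every $s\ge0$,
\begin{equation}\label{eq:key}
\sup_{|\sigma|\le5}|b_sg_tU(\sigma)\omega|\gg e^t\min_{0\le s'\le t}|b_{s+s'}\omega|\;.
\end{equation}
Write $\omega=\omega_0+\omega_1+\omega_2$, where the monomials of $\omega_j$ contain exactly $j$ of the vectors $e_0,e_1$. Let $A_j=|b_s\omega_j|=e^{(jm-2k)s}|\omega_j|$, so that
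$$
|b_{s+s'}\omega|=e^{-2ks'}\max\{A_0,\,e^{ms'}A_1,\,e^{2ms'}A_2\}\;.
$$
Let $\phi_1,\phi_2$ be the principal angles between the subspace defined by $\omega$ and $\RR e_0+\RR e_1$. For the Euclidean norm and $\omega$ of norm one, the squared norms of $\omega_0,\omega_1,\omega_2$ are the coefficients of $\prod_i(\sin^2\phi_i+T\cos^2\phi_i)$. Hence $A_0A_2\ll A_1^2$. (This is trivial if $k=1$.)

Let $\omega^0$ and $\omega^1$ be the parts of $\omega_1$ containing $e_0$ and $e_1$ respectively. By \eqref{eq:ode}, the derivative at $0$ of $(U(\sigma)\omega)^0$ is $\omega^1$ with $e_1$ replaced by $e_0$, up to $O(|\omega^0|+|\omega_2|)$. The coordinates of $U(\sigma)\omega$ have the form $\phi(x+\eps\sigma)$ with $\phi\in\F$, or are affine if $\eps=0$. So Lemma \ref{lem:good} gives
$$
|\omega_1|\ll\sup_{|\sigma|\le5}|(U(\sigma)\omega)^0|+|\omega_2|\;.
$$
Now $g_t$ multiplies the monomials containing $e_0$ by $e^{(m-k)t}$, and the others by $e^{-kt}$. The left side of \eqref{eq:key} is therefore
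$$
\gg e^{-kt}\max\{A_0,\,e^{mt}A_1,\,e^{mt}A_2\}\;.
$$
We compare this with $|b_{s+s'}\omega|$.
\begin{itemize}
\item If $A_0\le A_1$, take $s'=0$. The ratio is $\gg e^{(m-k)t}$.
\item If $A_0>e^{mt}A_1$, take $s'=t$. Then $e^{2mt}A_2\ll A_0$, and the ratio is $\gg e^{kt}$.
\item Otherwise, define $s'\in[0,t]$ by $A_0=e^{ms'}A_1$. Then $e^{2ms'}A_2\ll A_0$, and the ratio is $\gg e^{(m-k)(t-s')+ks'}$.
\end{itemize}
This proves \eqref{eq:key}. By Hodge duality, it also holds with every matrix $A$ replaced by $A^*$.

Let $\rho=\min\{1,\;e^{t/n}\min_{0\le s'\le t}\delta(b_{s+s'}\La)\}$. By \eqref{eq:key} and Minkowski's theorem, Theorem \ref{th:KM} applies to $\La^\natural$ and $(b_sg_tU(\sigma))^\natural$ with this $\rho$. Hence
$$
\int_{-5}^5\delta(b_sg_tU(\sigma)\La)^{-\beta}d\sigma\ll\rho^{-\beta}
\ll1+e^{-2\gamma t}\int_0^{t+1}\delta(b_{s+s'}\La)^{-\beta}ds'\;.
$$
Multiply by $e^{-\gamma s}$ and integrate. Since $\int_0^{t+1}e^{\gamma s'}ds'\ll e^{\gamma t}$, the first assertion follows.

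For the second, let $\omega\ne0$ be decomposable. The coordinate of $W(x)\omega$ along $e_0\wedge\dots\wedge e_{k-1}$ is a nonzero multiple of the Wronskian of $k$ independent analytic functions. By compactness of the Grassmannian, its supremum on $I$ is $\gg|\omega|$. As $b_s$ does not decrease this coordinate, Theorem \ref{th:KM} gives $\int_I\delta(b_s\La_x)^{-\beta}dx\ll1$ for all $s\ge0$. Hence $\Phi(\La_x)$ is integrable.
\end{proof}

\begin{coro}\label{cor:rec}
There exist $M,T_0>0$, with $R=e^{mT_0}\ge10$ and $e^{\gamma T_0/2}\ge2$, such that the following holds.
\begin{enumerate}
\item[(1)] For every state $y$ and $t\ge T_0$, we have $\Phi(y(\sigma,t))\le\max\{M,e^{-\gamma t/2}\Phi(y)\}$ for all $\sigma\in[-5,5]$ outside a set of measure at most $1/10$.
\item[(2)] If $y$ is flat and $\Phi(y)<+\infty$, there exists $\sigma\in[-2,2]$ such that $\Phi(y(\sigma,t))\ll1+\Phi(y)$ for all $t\ge0$.
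\end{enumerate}
\end{coro}

\begin{proof}
Assertion (1) is Markov's inequality. For (2), use (1) to choose successive moves $(\sigma_i,T_0)$ with $|\sigma_i|\le1$, and take $\sigma=\sum_{i\ge0}\sigma_iR^{-i}$.
\end{proof}

From now on, let $\G=\{\Phi\le M\}$. A {\it step} is a move $(\sigma,t)$ with $|\sigma|\le4$ and $T_0\le t\le T_0+1$. On flat states it acts by $g_tu(\sigma)$.

\subsection{Pairs of lattices differing by a central element}

A subset $Y$ of $\G$ is {\it stable} if $g_tu(\sigma)Y\cap\G\subset Y$ for every step $(\sigma,t)$.

\begin{prop}\label{prop:pairs}
Let $Y$ be a nonempty compact stable subset of $\G$. There exist arbitrarily small $a\ne0$ such that $Y\cap z(a)^{-1}Y\ne\emptyset$.
\end{prop}

\begin{proof}
Let $g=g_{T_0}$ and $\widehat Y=u([-2,2])Y$. For small $a,\bar a\in\RR^n$, define
$$
Z(a,\bar a)v=\Big(\frac{v_0}{1+a_1},\;v'+v_1a+v_0\bar a\Big)\;.
$$

We first find arbitrarily small $\bar a\ne0$ such that $\widehat Y$ contains a pair $\La$, $Z(0,\bar a)\La$. Fix $\La_0\in Y$. From each element of $Y$, there are two steps $(\sigma,T_0)$ landing in $Y$ whose parameters lie in $[-1,1]$ and differ by at least $1$. Iterating, we obtain uncountably many $s$ such that $g^ju(s)\La_0\in\widehat Y$ for all $j\ge0$. Let $\zeta>0$ be so small that $A\mapsto A\La$ is injective on $\{|A-1|\le R\zeta\}$ for every $\La\in\widehat Y$. Let $0<\rho<\zeta$.

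Take a large finite set of such numbers $s$, of diameter less than $\zeta$, and $N$ such that their distances exceed $\zeta R^{-N}$. By the pigeonhole principle, two of them satisfy $g^Nu(s')\La_0=Ag^Nu(s)\La_0$ with $|A-1|\le\rho$. For $0\le j\le N$, the lattice $g^ju(s')\La_0$ is the image of $g^ju(s)\La_0$ both by $A_j=g^{j-N}Ag^{N-j}$ and by $u(R^j(s'-s))$. For the least $j$ with $R^j|s'-s|\ge\zeta$, injectivity forces $|A_j-1|\ge\zeta$.

When $j$ decreases by one, the entries $(i,0)$ of $A_j$ with $i\ge1$ are multiplied by $R$. All other entries of $A_j-1$ remain at most $\rho$ in absolute value. So for some $j$ the former entries form a vector of norm in $[\zeta,R\zeta]$. Letting $\rho\to0$ gives the required pair, with $\zeta\le|\bar a|\le R\zeta$.

Next, a direct computation gives $gZ(a,\bar a)g^{-1}=Z(a,\bar a/R)$ and
$$
u(\sigma')Z(a,\bar a)=Z(a-\sigma\bar a,\bar a)\,u(\sigma)\;,\qquad
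\sigma'=\frac{\sigma}{(1+a_1)(1+a_1-\sigma\bar a_1)}\;.
$$
For small $a,\bar a$, the map $\sigma\mapsto\sigma'$ is $C^1$-close to the identity. Suppose that $\La$ and $Z(a,\bar a)\La$ lie in $\widehat Y$. By Corollary \ref{cor:rec} (1), there is $\sigma\in[1/2,1]$ such that $gu(\sigma)\La$ and $gu(\sigma')Z(a,\bar a)\La$ both lie in $\G$. They are obtained by steps from $Y$, so they lie in $Y$. They differ by $Z(a-\sigma\bar a,\bar a/R)$. Start from the pair found above, repeat, and pass to a limit. We obtain $\La$ and $Z(a,0)\La$ in $Y$, where $a=-\big(\sum_i\sigma_iR^{-i}\big)\bar a$ is small and nonzero.

Finally, $z(a)=g_sZ(a,0)$ where $e^{ms}=\lambda^2$. Choose $t$ with $t,t+s\in[T_0,T_0+1]$. For most $\sigma\in[-1,1]$, the lattices
$$
g_tu(\sigma)\La\qquad\text{and}\qquad z(a)g_tu(\sigma)\La=g_{t+s}\,u(\sigma/\lambda^2)\,Z(a,0)\La
$$
lie in $\G$, hence in $Y$.
\end{proof}

\section{Hall rays}

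The aim of this section is the following result.

\begin{theo}\label{th:main}
For all data $\D$, there exist $c_0,\nu>0$ such that, for every nontrivial subinterval $I'$ of $I$ and every continuous map $\varphi:I'\to\;]0,c_0]$,
$$
\dim_H\{x\in I':c_\D(x)=\varphi(x)\}\ge1-(\inf\varphi)^\nu\;.
$$
\end{theo}

Let $\mu(y,\sigma,T)=\min_{0\le t\le T}h(y(\sigma,t))$, a continuous function. Given $0<\eta<c$, a state $y$ is {\it $(c,\eta)$-successful} (in time $T$) if there is a move $(\sigma,T)$ such that $y(\sigma,T)\in\G$ and $|\mu(y,\sigma',T)-c|<\eta$ for every $\sigma'$ in its window. The main step is the next proposition, proved in Section \ref{sec:proofs}.

\begin{prop}\label{prop:main}
There exists $c_0>0$ such that every flat state in $\G$ is $(c,\eta)$-successful whenever $0<\eta<c\le c_0$.
\end{prop}

\subsection{Arcs of unsuccessful states}

For $K\ge M$, choose $t(K)\ge T_0+1$ with $e^{-\gamma t(K)/2}K\le M$. Then choose $\kappa(K)>0$ such that
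$$
h(y(\sigma,t))\ge3\kappa(K)\qquad\text{whenever }\Phi(y)\le K,\ |\sigma|\le5,\ 0\le t\le t(K)\;.
$$

\begin{lemm}\label{lem:succ}
Let $K\ge M$ and $0<\eta<c\le\kappa(K)$.
\begin{enumerate}
\item[(1)] If $\Phi(y)\le K$ and a step takes $y$ to a successful state, then $y$ is successful.
\item[(2)] If $y$ is flat and successful, there exist $T^*$ and a neighbourhood of $y$ in which every state with $\Phi\le K$ is successful in time $T^*$.
\item[(3)] Let $y$ be flat and $|\sigma|\le2$. If $\inf_{t\ge0}h(y(\sigma,t))=c$ and $\Phi(y(\sigma,t))\le K$ for all large $t$, then $y$ is successful.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) Compose the two moves. We have $h\ge3c$ during the first.

(2) Let $(\sigma,T)$ be a move making $y$ successful. There exist $\rho\in\;]0,e^{-mT}]$ and $\eta'<\eta$ such that, if $|\sigma_1-\sigma|\le\rho$, then $(\sigma_1,T)$ is a move on whose window $|\mu(y,\cdot,T)-c|<\eta'$. Let $\tilde y$ be any state with $\Phi(\tilde y)\le K$. By Proposition \ref{prop:contr}, we may choose such a $\sigma_1$ with $\Phi(\tilde y(\sigma_1,T))\le K'$, where $K'$ does not depend on $\tilde y$.

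Fix $N\ge1$ with $2^{-N}K'\le M$. Extend $(\sigma_1,T)$ by $N$ steps of duration $T_0$ with parameters in $[-1,1]$. By Corollary \ref{cor:rec} (1), each can be chosen so that the state issued from $y$ lands in $\G$, while for the state issued from $\tilde y$, the value of $\Phi$ is at least halved or becomes at most $M$. (For the first of these steps, note that the lattices of $y(\sigma_1,T)$ and $y(\sigma,T)\in\G$ differ by $u(s)$ with $|s|\le1$.)

The resulting move has duration $T^*=T+NT_0$ and takes $\tilde y$ into $\G$. For $\sigma'$ in its window and $T\le t\le T^*$, we have $h(y(\sigma',t))\ge3c$. Hence $|\mu(y,\sigma',T^*)-c|<\eta'$. By continuity, $|\mu(\tilde y,\sigma',T^*)-c|<\eta$ if $\tilde y$ is close enough to $y$.

(3) Suppose that $\Phi(y(\sigma,t))\le K$ for $t\ge T_1$. If $\sigma'$ is in the window of $(\sigma,T)$ and $T_1\le t\le T$, then $h(y(\sigma',t))\ge3c$. In particular $\mu(y,\sigma,T_1)=c$. For $T$ large, continuity gives $|\mu(y,\sigma',T)-c|<\eta$ on this window. Now append a move of duration $t(K)$ that lands in $\G$.
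\end{proof}

For $k\ge2$, let $\Omega_k=\{a\in\RR^n:|a|<k,\ 1+a_1>1/k\}$.

\begin{prop}\label{prop:drift}
For every $k\ge2$ there exists $\kappa_k>0$ with the following property. Let $0<\eta<c\le\kappa_k$, and assume that some flat state in $\G$, with second entry $x$, is not $(c,\eta)$-successful. Then there exist $\La\in\G$ and $a\in\RR^n$ with $|a|=1$ such that $(z(ra)\La,x,0)$ is not $(c,\eta)$-successful for any $r$ with $ra\in\Omega_k$.
\end{prop}

\begin{proof}
Let $K\ge M$ bound $\Phi$ on $z(\Omega_k)\G$, and let $\kappa_k=\kappa(K)$. Let $\LL$ be the set of $\La$ such that $(\La,x,0)$ is not successful. By Lemma \ref{lem:succ} (1) and (2), the set $\LL\cap\{\Phi\le K\}$ is compact, and every step maps it into $\LL$. So $\LL\cap\G$ is nonempty, compact and stable. By Zorn's lemma, it contains a minimal subset $Y$ with these three properties.

For $a\in\Omega_k$, the set $\{\La\in Y:z(a)\La\in\LL\}$ is compact. It is also stable, since $z(a)$ commutes with steps. Hence it is empty or equal to $Y$.

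Proposition \ref{prop:pairs} gives nonzero $a^{(i)}\to0$ such that, with $z_i=z(a^{(i)})$, the set $Y$ contains a pair $\La_i$, $z_i\La_i$. If $z_i^pY\subset\LL$, then $z_i^{p+1}\La_i$ and $z_i^{p-1}(z_i\La_i)$ lie in $\LL$. By the previous paragraph and induction, $z_i^pY\subset\LL$ for all $p\in\ZZ$ such that $z_i^p\in z(\Omega_k)$. The parameters of these powers run monotonically through $\Omega_k\cap\RR a^{(i)}$, with gaps at most $(1+k)|a^{(i)}|$. Take for $a$ a limit point of $a^{(i)}/|a^{(i)}|$, and use that $\LL\cap\{\Phi\le K\}$ is closed.
\end{proof}

\subsection{Deep excursions}\label{sec:exc}

We now describe the bottom of a deep excursion after rescaling. In type $(D)$, call $v_0$ the {\it small coordinate} of $v$ and put $p(v)=v_1$. In type $(S)$, call $v_1$ the small coordinate and put $p(v)=v_0$. Let $\pi:\RR^m\to\RR^n$ forget the small coordinate. A nonzero subgroup $\Delta$ of $\RR^m$ is {\it admissible} if $\pi$ is injective on $\Delta$, the group $\pi\Delta$ is discrete, and
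\begin{equation}\label{eq:adm}
\inf_{w\in\Delta-\{0\}}|p(w)|\,|\pi w|^{n-1}>0\;.
\end{equation}

\begin{lemm}\label{lem:approach}
There exists $\Theta>0$ with the following property. Let $\La_j\in\G$, $l_j\to+\infty$ and $a\in\RR^n$. After extracting a subsequence, there exist $\sigma_j\in[-3/2,3/2]$ and $t_j\to+\infty$ such that the lattices $\Xi_j=g_{t_j}u(\sigma_j)\La_j$ satisfy:
\begin{enumerate}
\item[(a)] $\Phi(\Xi_j)\ll e^{\beta l_j}$;
\item[(b)] for every $C$ there is $L$ such that $\delta(g_{-t}\Xi_j)\ge Ce^{-l_j}$ for $L\le t\le t_j$ and $j$ large;
\item[(c)] $e^{l_j}\Xi_j^\natural$ converges, in the Chabauty topology on closed subgroups of $\RR^m$, to an admissible subgroup $\Delta$;
\item[(d)] in type $(S)$, if $a''\ne0$, some $w\in\Delta$ satisfies $a''\cdot w''\ne0$ and $|w_0|N_x(0,w'')^n<\Theta$ for all $x\in I$.
\end{enumerate}
\end{lemm}

\begin{proof}
Write $l=l_j$. In type $(D)$, let $T=0$, $\sigma'_j=0$ and $\Ga_j=\La_j$.

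In type $(S)$, let $T=l^2$. By Proposition \ref{prop:contr} and \eqref{eq:phi}, the integrals over $\sigma\in[-1,1]$ of $\Phi(b_{l-s}g_Tu(\sigma)\La_j)$ for $0\le s\le l$, and of $\Phi(g_tu(\sigma)\La_j)$ for $t\ge0$, are $\ll1$. Sum the former over the integers $s$ with weights $e^{-\gamma s}$, and the latter over the integers $t\le T$ with weights $1/T$. We find $\sigma'_j\in[-1,1]$ such that $\Ga_j=b_lg_Tu(\sigma'_j)\La_j$ satisfies
\begin{equation}\label{eq:first}
\Phi(b_{-s}\Ga_j)\ll e^{\gamma s}\quad(0\le s\le l)\;,\qquad
\Phi(g_tu(\sigma'_j)\La_j)\ll T\quad(0\le t\le T)\;.
\end{equation}

In both types, the $\Ga_j$ lie in a compact set depending only on $\D$, and we may assume that they converge to $\Ga$. The covering radius of $\Ga^\natural$ is bounded. So there is $v\in\Ga^\natural$ with $|v|\ll1$ whose small coordinate is less than $|p(v)|$ in absolute value, and with $a''\cdot v''\ne0$ if $a''\ne0$. Let $v_j\in\Ga_j^\natural$ converge to $v$, and let $s_j\in\;]-1,1[$ be such that the small coordinate of $u(s_j)^\natural v_j$ is zero. Put $\sigma_j=\sigma'_j+e^{-mT}s_j$ and $t_j=T+l$.

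For $s\ge0$, let $\mathbf d_s$ be the map multiplying the small coordinate by $e^{ms}$. We have $e^sg_s=\mathbf d_s$ in type $(D)$, and $e^s(g_sb_{-s})^*=\mathbf d_s$ in type $(S)$. Therefore
\begin{equation}\label{eq:zoom}
e^{l}\,\Xi_j^\natural=\mathbf d_l\,(u(s_j)\Ga_j)^\natural\;.
\end{equation}
Since $\mathbf d_l$ is diagonal and does not decrease norms, (a) follows. The same identities, with \eqref{eq:phi} and \eqref{eq:first}, give $\delta(g_{-t}\Xi_j)\gg e^{-l+t-t/(2n)}$ for $0\le t\le l$. In type $(S)$, they are complemented by $\delta(g_{-t}\Xi_j)\gg T^{-1/\beta}$ for $l\le t\le t_j$, from \eqref{eq:first}. This proves (b).

Let $\Ga_\infty=\lim(u(s_j)\Ga_j)^\natural$. For all $s\ge0$, we have $\sys(b_s\Ga_\infty)\gg e^{-s/(2n)}$, by \eqref{eq:phi} in type $(D)$ and by \eqref{eq:first} in type $(S)$. Given $w\in\Ga_\infty-\{0\}$, choose $s\ge0$ such that $e^{-2s}|w|$ is a small constant multiple of $e^{-s/(2n)}$. Then $\max\{|w_0|,|w_1|\}\gg e^{-(n-1+1/(2n))s}$. Since $n-1+\frac1{2n}\le(n-1)(2-\frac1{2n})$, we get
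\begin{equation}\label{eq:dioph}
\max\{|w_0|,|w_1|\}\gg|w|^{1-n}\;.
\end{equation}

After extraction, the groups \eqref{eq:zoom} converge to a subgroup $\Delta$. A nonzero $w\in\Delta$ is a limit of vectors $\mathbf d_{l_j}w_j$, with $w_j\in(u(s_j)\Ga_j)^\natural$ nonzero. The $w_j$ converge to a nonzero vector of $\Ga_\infty$, whose small coordinate is zero and whose image under $\pi$ is $\pi w$. With \eqref{eq:dioph}, this shows that $\Delta$ is admissible, provided it is nonzero. It contains $\lim u(s_j)^\natural v_j$, which completes (c) and gives (d).
\end{proof}

The next lemma says that the set of parameters giving a deep excursion really moves under $z(ra)$. Fix $x\in I$, a vector $a$ with $|a|=1$, and an admissible subgroup $\Delta$. For $w\in\Delta-\{0\}$ and $r$ with $\lambda=1+ra_1>0$, let $F_r(w,\tau)=F_x\big((z(ra)u(\tau))^\natural w\big)$ and
$$
O_r(w)=\{\tau:F_r(w,\tau)<\Theta\}\;,\qquad\widehat O_r(w)=\{\tau:F_r(w,\tau)\le\Theta\}\;.
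$$
Let $O_r$ and $\widehat O_r$ be the unions of these intervals over $w$.

\begin{lemm}\label{lem:sens}
In type $(S)$, assume that assertion (d) above holds. Then there exist $r,r'$ such that $O_{r'}-\widehat O_r$ has positive measure.
\end{lemm}

\begin{proof}
Here the constants may depend on $x$, $a$ and $\Delta$. With $N=N_x$, we have
\begin{align*}
(D):\quad F_r(w,\tau)&=|w_0+\tau w_1|\;N(w'+rw_1a)^{n+\theta}\,\lambda^{-1-\theta}|w_1|^{-\theta}\;,\\
(S):\quad F_r(w,\tau)&=\lambda\,|w_0|\;N\big((w_1-\tau w_0-r\,a''\cdot w'')/\lambda,\;w''\big)^n\;.
\end{align*}

For fixed $r$, the lengths of the intervals $\widehat O_r(w)$ are summable. In type $(D)$, they are $\ll_r|w_1|^{-1}|w'|^{-n}$. By \eqref{eq:adm}, the first coordinates of the points of $\pi\Delta$ of norm at most $2Q$ are $\gg Q^{1-n}$ apart. So the shell $Q\le|w'|\le2Q$ contributes $\ll_rQ^{-1}\log(2+Q)$, and we sum over dyadic $Q$. In type $(S)$, a nonempty interval requires $|w_0||w''|^n\ll_r1$, which forces $|w''|\ll_r1$ by \eqref{eq:adm}. There are $O_r(1+Q)$ such $w$ with $|w_0|\le Q$, and the lengths are $\ll_r|w_0|^{-1-1/n}$.

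Assume that the lemma fails. Then the open set $O=\bigcup_rO_r$ is contained in every $\widehat O_r$ up to a null set. In particular, it has finite measure.

\medskip\noindent{\it Case $a_1=0$.} In type $(S)$, take $w$ as in (d). Then $O_0(w)$ is nonempty, and $O_r(w)$ is its translate by $-r\,a''\cdot w''/w_0$. Hence $O=\RR$, a contradiction.

In type $(D)$, the set $O$ is nonempty. Let $V$ be the span of $\pi\Delta$. If $a\notin V$, then $|w'+rw_1a|\gg|w'|+|rw_1|$. By dominated convergence, $\Leb(\widehat O_r)\to0$ as $r\to\infty$, a contradiction. If $a\in V$, Minkowski's theorem gives nonzero $w'\in\pi\Delta$ arbitrarily close to $\RR a$. As $w_1\ne0$, we can choose $r$ making $w'+rw_1a$ arbitrarily small. Then $O_r(w)$ is arbitrarily long, again a contradiction.

\medskip\noindent{\it Case $a_1\ne0$.} Now $\lambda$ ranges over $]0,+\infty[$. Let $p=p(w)$, and define $q\in\RR^{n-1}$, $\ell\in\RR$ and a norm $\widetilde N$ by
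\begin{align*}
(D):\quad&q=w''-w_1a''/a_1\;,&&\ell=-w_0\;,&&\widetilde N(s,q)=N\big(sa/a_1+(0,q)\big)\;,\\
(S):\quad&q=w''\;,&&\ell=w_1+a''\cdot w''/a_1\;,&&\widetilde N(s,q)=N(s-a''\cdot q/a_1,\;q)\;.
\end{align*}
Then $F_r(w,\tau)$ is respectively
\begin{equation}\label{eq:two}
|\ell-\tau p|\;\widetilde N(\lambda p,q)^{n+\theta}\lambda^{-1-\theta}|p|^{-\theta}
\qquad\text{or}\qquad
\lambda|p|\;\widetilde N\big((\ell-\tau p)/\lambda,\,q\big)^n\;.
\end{equation}
Through $(p,q)$, identify $\Delta$ with a lattice in a subspace $V$ of $\RR^n$, of dimension $k\ge1$. Then $\ell$ extends to a linear form on $V$.

If $q=0$ for some nonzero $w$, then \eqref{eq:two} gives $O=\RR$. So $q\ne0$. Take $\lambda=|q|/|p|$ in type $(D)$, and take for $\lambda$ a small constant multiple of $|p|^{-1}|q|^{-n}$ in type $(S)$. We find that
\begin{equation}\label{eq:int}
O\text{ contains an interval with centre }\ell/p\text{ and length }\gg p^{-2}|q|^{1-n}\;.
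\end{equation}
Hence $O$ is nonempty, and $p^2|q|^{n-1}\gg1$ on $\Delta-\{0\}$.

Suppose that $(1,0)\notin V$, so that $|(p,q)|\ll|q|$ on $V$. In type $(D)$, this gives $\Leb(\widehat O_r)\ll\lambda^{1+\theta}$. In type $(S)$, it gives $F_r\gg\lambda|p||q|^n\gg\lambda$ by \eqref{eq:adm}, so $\widehat O_r$ is empty for large $\lambda$. Both are impossible.

Therefore $(1,0)\in V$, and $\Delta_\lambda=\{(\lambda p,q):(p,q)\in\Delta\}$ is a lattice in $V$ with covolume proportional to $\lambda$. Its nonzero vectors have norm at least $(\lambda^2p^2|q|^{n-1})^{1/m}\gg\lambda^{2/m}$. By Minkowski's theorem, $\lambda^{2/m}\ll\lambda^{1/k}$ for all $\lambda>0$. So $k=m/2$, and the lattices $\lambda^{-1/k}\Delta_\lambda$ stay in a compact set. They have bases which are bounded, together with their dual bases.

The corresponding $w\in\Delta$ satisfy $|\lambda p|,|q|\ll\lambda^{1/k}$, hence $p^2|q|^{n-1}\ll1$. Since $O$ has finite measure, \eqref{eq:int} shows that $\ell/p$ is bounded for these $w$. Thus $|\ell(w)|\ll\lambda^{1/k-1}$. A fixed vector $(0,q)\in V$ is a combination of these $w$ with coefficients $O(\lambda^{-1/k})$. So $\ell(0,q)=O(1/\lambda)$ for all $\lambda$, and $\ell(0,q)=0$. We conclude that $\ell=\tau_*p$ on $V$ for some $\tau_*\in\RR$.

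For fixed $r$, the nonempty intervals $\widehat O_r(w)$ now shrink to $\tau_*$ as $w\to\infty$. Hence $\widehat O_r\cup\{\tau_*\}$ is closed, and it contains the closure of $O$. Choose a boundary point $\tau\ne\tau_*$ of $O$. For every $r$, some $w$ satisfies $F_r(w,\tau)=\Theta$. For fixed $w$, by \eqref{eq:two}, this equation reads
$$
\widetilde N(\lambda p,q)=C\lambda^{(1+\theta)/(n+\theta)}
\qquad\text{or}\qquad
\widetilde N\big(\lambda^{-1}(\ell-\tau p),q\big)=C(\lambda^{-1})^{1/n}\;,
$$
with $C>0$. As functions of $\lambda$, respectively of $\lambda^{-1}$, the left side is convex and the right side is strictly concave, because $n\ge2$. So there are at most two solutions for each $w$. Since $\Delta$ is countable, this is a contradiction.
\end{proof}

\subsection{Prescribing the lower limit}\label{sec:proofs}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Assume the contrary. By Proposition \ref{prop:drift}, there exist $0<\eta_j<c_j$ with $c_j\to0$, points $x_j\in I$, lattices $\La_j\in\G$ and unit vectors $a^{(j)}$ such that
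\begin{equation}\label{eq:fail}
(z(\rho a^{(j)})\La_j,x_j,0)\text{ is not }(c_j,\eta_j)\text{-successful if }\rho a^{(j)}\in\Omega_j\;.
\end{equation}
We extract subsequences freely, and assume that $x_j\to x$ and $a^{(j)}\to a$. Define $l_j$ by $c_j=\Theta e^{-ml_j}$, and apply Lemmas \ref{lem:approach} and \ref{lem:sens}. We obtain $r$, $r'$, a vector $w^*\in\Delta$, and a compact set $E\subset O_{r'}(w^*)-\widehat O_r$ of positive measure. Avoiding one value of $\tau$, we may assume that for $\tau\in E$, the vector $v=(z(r'a)u(\tau))^\natural w^*$ has $v_0\ne0$ and $v'\ne0$. The constants may now depend on these objects, but not on $j$.

Write $l=l_j$ and $T=\lceil l^2\rceil$. By Proposition \ref{prop:contr} and Lemma \ref{lem:approach} (a),
$$
\int_E\Phi(g_tu(\tau)\Xi_j)\,d\tau\ll1+e^{\beta l-\gamma t}\qquad(t\ge0)\;.
$$
Summing over integer times with suitable weights, we find $\tau\in E$ such that $\Phi(g_Tu(\tau)\Xi_j)\ll1$ and
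$$
\Phi(g_tu(\tau)\Xi_j)\ll(1+t)^2\,(1+e^{\beta l-\gamma t})\qquad(0\le t\le T)\;.
$$
By Corollary \ref{cor:rec} (2), there is $\tau_j$ within $2e^{-mT}$ of $\tau$ which satisfies the same bounds, and also
\begin{equation}\label{eq:tail}
\Phi(g_tu(\tau_j)\Xi_j)\ll1\qquad(t\ge T)\;.
\end{equation}
Combine these bounds with Lemma \ref{lem:approach} (b). For every $C$ there is $L$ such that, for $j$ large,
\begin{equation}\label{eq:far}
\delta(g_tu(\tau_j)\Xi_j)\ge Ce^{-l_j}\qquad\text{whenever }t\ge-t_j\text{ and }|t|\ge L\;.
\end{equation}
Assume that $\tau_j\to\tau_\infty\in E$. Let $\sigma_j^*=\sigma_j+e^{-mt_j}\tau_j$, which lies in $[-2,2]$ for $j$ large. For $\rho$ between $r$ and $r'$, put
$$
\mu_j(\rho)=\inf_{t\ge0}h_{x_j}\big(z(\rho a^{(j)})g_tu(\sigma^*_j)\La_j\big)
=\inf_{t\ge-t_j}h_{x_j}\big(z(\rho a^{(j)})g_tu(\tau_j)\Xi_j\big)\;.
$$
By \eqref{eq:tail} the orbit is relatively compact, so $\mu_j$ is continuous. We claim that $\mu_j(r')<c_j\le\mu_j(r)$ for $j$ large.

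There is a time $t$ at which $G_x\big((z(r'a)g_tu(\tau_\infty))^\natural w^*\big)=F_{r'}(w^*,\tau_\infty)<\Theta$. Since $w^*$ is a limit of vectors of $e^{l_j}\Xi_j^\natural$, continuity and homogeneity of $G$ give $\mu_j(r')<\Theta e^{-ml_j}=c_j$.

Suppose that $\mu_j(r)<c_j$ for infinitely many $j$. Then there are times $t'_j\ge-t_j$ and nonzero $w_j\in e^{l_j}\Xi_j^\natural$ with
$$
G_{x_j}\big((z(ra^{(j)})g_{t'_j}u(\tau_j))^\natural w_j\big)<\Theta\;.
$$
Since $G_{x_j}(v)\gg|v|^m$, the bound \eqref{eq:far} shows that $t'_j$ is bounded, and then that $w_j$ is bounded. By \eqref{eq:zoom}, $|w_j|\gg1$. A limit $w\in\Delta-\{0\}$ satisfies $F_r(w,\tau_\infty)\le\Theta$, contrary to $\tau_\infty\notin\widehat O_r$. The claim is proved.

By the intermediate value theorem, $\mu_j(\rho_j)=c_j$ for some $\rho_j$ between $r$ and $r'$. By \eqref{eq:tail}, the function $\Phi$ is eventually bounded along the corresponding orbit by a constant $K\ge M$ independent of $j$. For $j$ large, we have $c_j\le\kappa(K)$ and $\rho_ja^{(j)}\in\Omega_j$. Lemma \ref{lem:succ} (3) now contradicts \eqref{eq:fail}.
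\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Let $c_0\le\kappa(M)$ be small and as in Proposition \ref{prop:main}, and let $\nu=\beta/(8m)$. By shrinking $I'$, it suffices to prove the bound $1-c^\nu$ when $I'$ is compact and $\varphi\le c\le c_0$. We use two kinds of moves from a state $y\in\G$.

\medskip\noindent{\it Free moves.} Let $T=\lfloor c^{-\beta/(4m)}\rfloor$ and $R_1=e^{mT}$. By Proposition \ref{prop:contr}, the set of $\sigma\in[-1,1]$ with $\Phi(y(\sigma,t))>T^2$ for some integer $t\in[0,T]$ has measure $\ll1/T$. For the other $\sigma$, we have $\mu(y,\cdot,T)\gg T^{-2m/\beta}\ge c^{1/2}$ on the window of $(\sigma,T)$. So, if $c_0$ is small, a set of $\sigma\in[-1,1]$ of measure at least $1$ satisfies both $y(\sigma,T)\in\G$ and $\mu(y,\cdot,T)\ge2c$ on the window. Select $\lfloor R_1/40\rfloor$ of them, at mutual distances at least $20/R_1$.

\medskip\noindent{\it Forced moves.} Let $\eta_k=(\min\varphi)/(k+1)$, and choose a finite $\eta_k$-dense subset $\mathcal C_k$ of $\varphi(I')$. The flat states in $\G$ form a compact set. By Proposition \ref{prop:main} and Lemma \ref{lem:succ} (2), there exist $\eps_k,T_k>0$ such that every state $(\La,x,\eps)\in\G$ with $\eps\le\eps_k$ is $(c',\eta_k)$-successful in time at most $T_k$, for every $c'\in\mathcal C_k$. The $k$-th forced move is one such move, for a $c'$ within $\eta_k$ of $\varphi(x)$.

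\medskip
By Proposition \ref{prop:contr} and Corollary \ref{cor:rec} (1), there is a state $(g_t\La_x,x,e^{-mt})\in\G$ whose interval $[x-5\eps,x+5\eps]$ lies in $I'$. From it, build a tree by performing $N_1$ rounds of free moves, the first forced move, $N_2$ rounds of free moves, the second forced move, and so on. Take $N_k\ge k(T_1+\dots+T_k)$, and so large that $\eps\le\eps_k$ before the $k$-th forced move.

Along each branch, the intervals are nested and shrink to a point $\xi$. The function $t\mapsto h_\xi(g_t\La_\xi)$ is at least $2c$ during the free moves. Its minimum during the $k$-th forced move tends to $\varphi(\xi)$. By Lemma \ref{lem:dani}, $c_\D(\xi)=\varphi(\xi)$ for all but countably many of these $\xi$.

After $N$ free rounds there are $\lfloor R_1/40\rfloor^N$ intervals, at mutual distances at least $R_1^{-N(1+o(1))}$. Give them equal masses. By the mass distribution principle, the set of points $\xi$ has dimension at least $\log\lfloor R_1/40\rfloor/\log R_1=1-O(1/T)$. This is at least $1-c^\nu$ if $c_0$ is small.
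\end{proof}

\section{Applications to Diophantine approximation}

\subsection{Approximation on curves}

\begin{proof}[Proof of Theorem \ref{th:curves}]
Let $f=(f_1,\dots,f_n)$ and $f_0=1$. These functions are analytic and independent, so their Wronskian does not vanish on some compact interval $I$.

For $(p,q)\in\RR\times\RR^n$ and $v=W(x)(p,q)$, we have $v_0=\chi(x)(p+q\cdot f(x))$, and $q\mapsto v'$ is a linear isomorphism. Take type $(D_0)$ and $N_x(v')=\chi(x)^{-1/n}\|q\|$. Then $F_x(v)=\|q\|^n|p+q\cdot f(x)|$, so $c_\D(x)=c_{\rm lin}(f(x))$.

For $(q,p)\in\RR\times\RR^n$ and $v=W(x)^*(q,p)$, we have
$$
q=\chi(x)v_0\;,\qquad p-qf(x)=\chi(x)\sum_{i=1}^nv_i\,f^{(i)}(x)/i!\;.
$$
Take type $(S)$ and $N_x(v')=\chi(x)^{1/n}\|p-qf(x)\|$. Then $F_x(v)=|q|\,\|qf(x)-p\|^n$, so $c_\D(x)=c_{\rm sim}(f(x))$. In both cases, apply Theorem \ref{th:main} with $\varphi$ constant.
\end{proof}

\subsection{Approximation by algebraic numbers}

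Take $I=[-1,1]$, $f_j(x)=x^j$ and $N_x(v')=H\big(\sum_{i=1}^nv_i(X-x)^i\big)$. Then $\chi=1$, and $\La_\xi$ consists of the vectors $v$ of Taylor coefficients at $\xi$ of the integer polynomials $P$ of degree at most $n$. We have $N_\xi(v')=H(P-P(\xi))$, which is within $1$ of $H(P)$ if $|P(\xi)|\le1$. For transcendental $\xi\in I$, it follows that $c_\D(\xi)=c'_n(\xi)$ in type $(D_0)$, and that in type $(D_1)$
$$
c_\D(\xi)=\liminf_{H(P)\to+\infty}H(P)^{n+1}\,\Big|\frac{P(\xi)}{P'(\xi)}\Big|\;.
$$

Let $\mathcal E$ be the set of $\xi\in\RR$ such that $H(\alpha)^{n+1}|\xi-\alpha|$ is bounded on an infinite set of complex algebraic numbers $\alpha$ of degree less than $n$. There are $O(Q^{n-1})$ such algebraic numbers of height $Q$, so $\dim_H\mathcal E\le n/(n+1)$.

\begin{lemm}\label{lem:roots}
In type $(D_1)$, we have $c_\D(\xi)=c_n(\xi)$ for every transcendental $\xi\in I-\mathcal E$.
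\end{lemm}

\begin{proof}
Let $P$ be irreducible over $\QQ$, of degree $n$ and large height $H$, with a root $\alpha$ such that $|\xi-\alpha|=O(H^{-n-1})$. By Mahler's separation bound \cite{Mah}, the other roots are at distance $\gg H^{1-n}$ from $\alpha$. Hence $\alpha$ is real, and
$$
\frac{P'(\xi)}{P(\xi)}=\frac1{\xi-\alpha}+O(H^{n-1})=\frac{1+o(1)}{\xi-\alpha}\;.
$$
Since $\xi\notin\mathcal E$, this gives $c_\D(\xi)\le c_n(\xi)$.

Conversely, consider polynomials $P$ with $H(P)\to+\infty$ and $H(P)^{n+1}|P(\xi)/P'(\xi)|$ bounded. The root $\alpha$ of $P$ closest to $\xi$ satisfies $|\xi-\alpha|\le n|P(\xi)/P'(\xi)|$. Also $H(\alpha)\ll H(P)$, by Gelfond's inequality (see \cite[Appendix A]{Bug}). As $\xi$ is transcendental and not in $\mathcal E$, we have $H(\alpha)\to+\infty$ and eventually $\deg\alpha=n$. Then $P$ is an integer multiple of the minimal polynomial of $\alpha$, so $H(\alpha)\le H(P)$. The first paragraph gives $c_n(\xi)\le c_\D(\xi)$.
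\end{proof}

\begin{proof}[Proof of Theorem \ref{th:alg}]
Let $c_0,\nu$ be given by Theorem \ref{th:main}, with $c_0$ decreased so that $1-c_0^\nu>n/(n+1)$. Removing $\mathcal E$ and the algebraic numbers then does not affect the dimension bound. So Theorem \ref{th:main} holds on $[-1,1]$ with $c_n$ or $c'_n$ in place of $c_\D$. Since $P(X)\mapsto X^nP(1/X)$ preserves heights,
$$
c_n(1/\xi)=\xi^{-2}\,c_n(\xi)\;,\qquad c'_n(1/\xi)=|\xi|^{-n}\,c'_n(\xi)\;.
$$

For (1), take $\varphi=c$ for an interval inside $[-1,1]$. For an interval outside $[-1,1]$, take $\varphi(\xi)=c\,\xi^2$, respectively $\varphi(\xi)=c|\xi|^n$, on its image under $\xi\mapsto1/\xi$.

For (2), let $c>0$ be arbitrary, and use these last two functions on an interval $]0,\rho]$ so short that $\varphi\le c_0$. Then $\inf\varphi=0$, so the set of $\xi$ with $c_n(1/\xi)=c$, respectively $c'_n(1/\xi)=c$, has dimension $1$. Finally, both constants vanish at Liouville numbers.
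\end{proof}

\end{document}
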